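# The sharp bound for property $N_p$ on general abelian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a general complex abelian surface with a polarization of type $(1,d)$ satisfies property $N_p$ if and only if $d\ge 3p+7$. The best previous sufficient condition was quadratic in $p$. This settles the 1998 conjecture of Gross and Popescu, who predicted the bound $d\ge 2p+8$: a linear bound holds, but its slope is $3$. We also prove that a general $g$-dimensional abelian variety of type $(1,\dots,1,d)$ has ideal generated by quadrics when $d\ge 3\cdot 2^g-2$, which is asymptotically optimal.

## 1. Introduction

We work over $\mathbb C$. Let $L$ be an ample line bundle on an abelian variety $A$. The Koszul group $K_{p,k}(A,L)$ is the middle cohomology of
$$\Lambda^{p+1}H^0(L)\otimes H^0(L^{k-1})\to\Lambda^{p}H^0(L)\otimes H^0(L^{k})\to\Lambda^{p-1}H^0(L)\otimes H^0(L^{k+1}).$$
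Property $N_p$ means that $K_{i,k}(A,L)=0$ for all $i\le p$ and $k\ge2$. Thus $N_0$ is projective normality, $N_1$ adds that the ideal is generated by quadrics, and $N_p$ adds that its next $p-1$ syzygy modules are generated by linear syzygies.

### Previous results

Let $(A,L)$ be a general abelian surface of type $(1,d)$. Property $N_0$ holds for $d\ge7$, by work of Lazarsfeld, Iyer [Iy] and Fuentes García [FG]. Gross and Popescu [GP] proved $N_1$ for $d\ge10$. They conjectured that $N_{\lfloor d/2\rfloor-4}$ holds for all $d\geq 10$ [GP, Conjecture (b)].

For arbitrary $p$, only quadratic bounds were known [LPP, KL, I1, I2]. The best is due to Rojas [R]: for $p\geq 1$, property $N_p$ holds if $d>(p+2)^2$. It comes from the basepoint-freeness threshold of Jiang and Pareschi [JP], through criteria of Caucci [C] and Ito [I3] which require the threshold to be at most $1/(p+2)$. The threshold of a very general surface is now known exactly [R, I4]. It is always at least $1/\sqrt d$, so these criteria cannot give a subquadratic bound.

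### New results

**Theorem A.** *Let $p\ge0$.*

1. *If $d\ge 3p+7$, a general abelian surface of type $(1,d)$ satisfies $N_p$.*
2. *If $d\le 3p+6$, no abelian surface of type $(1,d)$ satisfies $N_p$. More precisely, if $p+2\le d\le 3p+6$, then $K_{p,2}(A,L)\ne0$ for every $(A,L)$ of this type.*

So the Gross–Popescu conjecture is true for $d=10,11,13$, and false for $d=12$ and for every $d\ge14$. The condition $d\ge3p+7$ says exactly that the variety of $(p+2)$-secant $(p+1)$-planes of $A\subset\mathbb P^{d-1}$ has expected dimension less than $d-1$. Unlike the result of Rojas, part (1) does not specify which surfaces are general.

In dimension $g$, Ito [I2] proved that a general $(A,L)$ of type $(1,\dots,1,d)$ satisfies $N_1$ when $d\ge(3^{g+1}-1)/2$. Our method gives the correct asymptotics.

**Theorem B.** *Let $g\ge2$. A general $g$-dimensional abelian variety of type $(1,\dots,1,d)$ satisfies $N_1$ if $d\ge 3\cdot2^g-2$. Conversely, $N_1$ implies*
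$$d\ge 3\cdot 2^g-\frac{3^{g+1}-1}{2^{g+1}-1}.$$

### Method

For the vanishing we degenerate the ring of theta functions, following Mumford [M]. For surfaces the limit is the ring of a translation scroll over an elliptic curve $C$. Related degenerations are used in [DHS, GP], and the strategy is analogous to the use of tangent developables in [AFPRW]. As in [V, EL], we express Koszul cycles as sections of sheaves on a symmetric product. The problem then becomes a regularity estimate for one vector bundle on $\mathbb P^{p+1}$.

Nonvanishing of Koszul cohomology on a special fibre says nothing about the general fibre. We use instead a cup product on $A^{p+2}$ which must vanish if $K_{p,2}(A,L)=0$. On a special surface, we show that this product is nonzero and that the cohomology group one degree lower vanishes. Together, these two conditions are open in families.

### Conventions

Polarized abelian varieties of a given type form an irreducible family [BL, Chapter 8]. The number $\dim K_{p,k}$ is upper semicontinuous in this family and is unchanged by translating $L$. Hence vanishing for one member implies vanishing for the general member, and nonvanishing for the general member implies nonvanishing for all.

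Throughout, $n=p+2\geq 2$. We write $X_n$ for the $n$-th symmetric product of $X$. For a line bundle $M$ on $X$, we write $M_{(n)}$ for the line bundle on $X_n$ of symmetric sections of $M^{\boxtimes n}$.

## 2. A degeneration of the Koszul complex

Put $h=g-1$. For Theorem A only $h=1$ is needed.

Fix $\rho$ with $0<|\rho|<1$, and let $C=\mathbb C^*/\rho^{\mathbb Z}$. Let $M$ be the line bundle of degree $d$ on $C$ whose local sections are the functions with $f(\rho z)=z^{-d}f(z)$. Put $V=H^0(C,M)$.

Choose $u_1,\dots,u_h\in\mathbb C^*$ of absolute value $1$. For $m\in\mathbb Z^h$, let $\tau_m\in C$ be the class of $u^m=\prod u_i^{m_i}$. We write the group $C$ additively, and $f(z+\tau_m)$ means $f(u^mz)$. Define
$$Q(m)=\sum_{0\le i<j\le h}(m_i-m_j)^2\quad(\text{with } m_0=0),\qquad b(m,v)=Q(m+v)-Q(m)-Q(v).$$
For $h=1$ we have $Q(m)=m^2$.

For $0<|q|<1$, let $A_q$ be the quotient of $\mathbb C^*\times(\mathbb C^*)^h$, with coordinates $(z,w)$, by the translations
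$$\gamma:\ z\mapsto\rho z,\ \ w^m\mapsto u^{dm}w^m,\qquad\qquad \gamma_v:\ z\mapsto u^vz,\ \ w^m\mapsto q^{b(m,v)}w^m\quad(v\in\mathbb Z^h).$$
Let $L_q$ be the line bundle whose local sections satisfy
$$s\circ\gamma=z^{-d}s,\qquad s\circ\gamma_v=q^{-Q(v)}w^{-v}s .$$
Substitute $z=e^{2\pi i\zeta_0/d}$ and $w_j=e^{2\pi i\zeta_j}$. The period matrix becomes $(Z,\operatorname{diag}(d,1,\dots,1))$, with $Z$ symmetric and $\operatorname{Im}Z>0$. The factors of automorphy are the classical ones, up to constants. So $(A_q,L_q)$ is a polarized abelian variety of type $(1,\dots,1,d)$.

For a finite multiset $S$ in $\mathbb Z^h$, put $a(S)=\sum_{m\in S}m$ and $Q(S)=\sum_{m\in S}Q(m)$. Call $S$ *balanced* if the difference of any two of its elements lies in $\pm\{0,1\}^h$.

**Lemma 2.1.** *Among the multisets of given size $k\geq1$ and given sum $a$, exactly one is balanced. It is the unique minimizer of $Q(S)$.*

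*Proof.* A balanced multiset is totally ordered coordinatewise, and each coordinate takes at most two consecutive values on it. This forces it to be $\{\lfloor (a+i\mathbf 1)/k\rfloor:0\le i<k\}$, where $\mathbf 1=(1,\dots,1)$. This multiset is indeed balanced with sum $a$.

Also, $S$ is balanced exactly when, for all $0\le i<j\le h$, the values of $m_i-m_j$ on $S$ differ by at most $1$. Since the sum of these values is fixed, this is the condition for each $\sum_{m\in S}(m_i-m_j)^2$ to be minimal. ∎

We may therefore write the Laurent expansion of a section of $L_q^k$ as
$$s=\sum_S q^{Q(S)}s_S(z)\,w^{a(S)},$$
where $S$ runs over the balanced multisets of size $k$. The functional equations become
$$s_S\in H^0(C,M_S),\quad\text{where } M_S=\bigotimes_{m\in S}t_{\tau_m}^*M,\qquad s_{S+v}(z)=s_S(z+\tau_v).\tag{2.1}$$
Conversely, every such collection $(s_S)$ gives a convergent series, since $Q$ is positive definite. Thus $H^0(L_q^k)$ is identified with the space $R_k$ of collections (2.1), which does not depend on $q$. In particular $R_1=V$, through
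$$\Theta f=\sum_m q^{Q(m)}f(u^mz)w^m.\tag{2.2}$$

The multiplication $V\otimes R_k\to R_{k+1}$ is given by
$$(f\cdot s)_S=\sum_{m+a(S')=a(S)}q^{Q(m)+Q(S')-Q(S)}f(z+\tau_m)\,s_{S'}(z).$$
By Lemma 2.1, the exponents are nonnegative and vanish exactly when $S=S'\cup\{m\}$. So the Koszul complex
$$\Lambda^{n-1}V\otimes R_1\longrightarrow\Lambda^{n-2}V\otimes R_2\longrightarrow\Lambda^{n-3}V\otimes R_3\tag{2.3}$$
extends holomorphically to $q=0$.

Identify $\Lambda^iV$ with the alternating sections of $M^{\boxtimes i}$ on $C^i$. Up to a nonzero constant, the differential at $q=0$ is
$$(\kappa s)_S(x_1,\dots,x_{i-1};z)=\sum_{m}s_{S\setminus m}(x_1,\dots,x_{i-1},z+\tau_m;z).\tag{2.4}$$
Here $m$ runs over the distinct elements of $S$, and $S\setminus m$ is obtained by removing one copy of $m$. If (2.3) is exact at $q=0$, then $K_{n-2,2}(A_q,L_q)=0$ for small $q\ne0$.

## 3. Reduction to projective space

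Let $E=\{0,1\}^h\setminus\{0\}$. Assume that each $\tau_e$ with $e\in E$ has order greater than $n$, possibly infinite.

The sum map $C_n\to C$ is a projective bundle. Let $\mathbb P\cong\mathbb P^{n-1}$ be a fibre. Translation of divisors defines an étale Galois cover of degree $n^2$,
$$\nu:C\times\mathbb P\to C_n .$$

Let $\mathcal A$ be the line bundle on $C_n$ of alternating functions on $C^n$. Then $\mathcal A\cong\omega_{C_n}$ and $\mathcal A^2=\mathcal O(-\Delta_0)$, where $\Delta_0$ is the prime divisor of nonreduced divisors. The line bundle $\mathcal D=M_{(n)}\otimes\mathcal A$ consists of the alternating sections of $M^{\boxtimes n}$. We have
$$\nu^*\mathcal A\cong\mathcal O_C\boxtimes\mathcal O(-n),\qquad \nu^*\mathcal D\cong M'\boxtimes\mathcal O(d-n),\quad\deg M'=nd.\tag{3.1}$$

Consider the finite maps
$$\alpha:C_{n-1}\times C\to C_n,\quad (D,z)\mapsto D+[z],$$
$$\beta_e:C_{n-2}\times C\to C_n,\quad (D,z)\mapsto D+[z]+[z+\tau_e].$$
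Put $\mathcal T=\alpha_*\mathcal O$, $\mathcal B_e=\beta_{e*}\mathcal O$ and $\mathcal B=\bigoplus_{e\in E}\mathcal B_e$. The map $\beta_e$ factors through $\alpha$ by each of the two closed embeddings
$$\epsilon_e(D,z)=(D+[z+\tau_e],\,z),\qquad\epsilon_e'(D,z)=(D+[z],\,z+\tau_e).$$
Define
$$\partial=(\epsilon_e^*-\epsilon_e'^*)_{e\in E}:\mathcal T\to\mathcal B .$$
The trace gives a splitting $\mathcal T|_{\mathbb P}=\mathcal O\oplus\mathcal T_0$, and $\partial$ kills the summand $\mathcal O$. Our basic object is the sheaf of rank $n-1$ on $\mathbb P$
$$\mathcal G=\ker\big(\partial|_{\mathbb P}:\mathcal T_0\to\mathcal B|_{\mathbb P}\big).$$

**Lemma 3.1.**

1. *The sheaf $\mathcal T_0$ is locally free of degree $-n$. The sheaf $\mathcal B_e|_{\mathbb P}$ is Cohen–Macaulay of codimension one, with $c_1=2n$.*
2. *We have $H^0(\mathcal T_0)=0$. For $k>0$, we have $H^i(\mathcal T_0(-k))=0$ if $i<n-1$, and $H^i(\mathcal B|_{\mathbb P}(-k))=0$ if $i<n-2$.*

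*Proof.* The scheme $\alpha^{-1}(\mathbb P)$ is a $\mathbb P^{n-2}$-bundle over $C$. The scheme $\beta_e^{-1}(\mathbb P)$ is a $\mathbb P^{n-3}$-bundle over $C$, or four reduced points if $n=2$. Both are smooth and finite over $\mathbb P$, and the first is connected. Together with Kodaira vanishing, this gives everything except the degrees.

A general line in $\mathbb P$ is a basepoint-free pencil, defining a map $\lambda:C\to\mathbb P^1$ of degree $n$. The restriction of $\mathcal T$ to this line is $\lambda_*\mathcal O_C$, which has degree $-n$. The restriction of $\mathcal B_e$ has length equal to the number of solutions of $\lambda(z)=\lambda(z+\tau_e)$, counted with multiplicity. This number is $2n$. ∎

For $D\in C_n$, let $\Gamma_D$ be the following graph. Its vertices are the points of $\operatorname{Supp}D$. It has an edge from $z$ to $z+\tau_e$ for each pair $(z,e)$ such that both points lie in $\operatorname{Supp}D$.

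**Lemma 3.2.** *If $\Gamma_D$ is a forest, then $\partial$ is surjective at $D$.*

*Proof.* The analytic stalk of $\mathcal T$ at $D$ is a product of local rings indexed by the vertices, and that of $\mathcal B$ is a product indexed by the edges. On each edge, $\partial$ is the difference of the restrictions from the two endpoints. Each of these restrictions is surjective, because $\epsilon_e$ and $\epsilon'_e$ are closed embeddings. Choose a root in each tree and construct a preimage one vertex at a time, moving away from the root. ∎

Call a cycle $s\in\Lambda^{n-2}V\otimes R_2$ at $q=0$ *reduced* if $s_{\{0,0\}}=0$. By (2.1), a reduced cycle is determined by its components $s_e=s_{\{0,e\}}$ for $e\in E$.

**Proposition 3.3.** *Let $d>n$. The components $(s_e)$ of a reduced cycle form a section of $\mathcal B\otimes\mathcal D$. Suppose that*

- (a) *every such section lies in the subsheaf $\operatorname{im}(\partial)\otimes\mathcal D$;*
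- (b) *$H^1(\mathbb P,\mathcal G(d-n))=0$.*

*Then $K_{n-2,2}(A,L)=0$ for a general $(A,L)$ of type $(1,\dots,1,d)$.*

*Proof.* The pullback of $\mathcal D$ to $C^n$ is the sheaf of sections of $M^{\boxtimes n}$ that vanish on all diagonals, with the action of $\mathfrak S_n$ twisted by the sign. Write $x=(x_1,\dots,x_{n-2})$. Then
$$H^0(\mathcal T\otimes\mathcal D)=H^0(\alpha^*\mathcal D)=\{\phi\in\Lambda^{n-1}V\otimes V:\ \phi(x,z;z)=0\}.$$
Similarly, pull back along $(x,z)\mapsto(x,z+\tau_e,z)$. This identifies $H^0(\mathcal B_e\otimes\mathcal D)$ with the elements of $\Lambda^{n-2}V\otimes H^0(M_{\{0,e\}})$ that vanish when some $x_i$ equals $z$ or $z+\tau_e$. For a reduced cycle, these two vanishings are the equations $(\kappa s)_{\{0,0,e\}}=0$ and $(\kappa s)_{\{0,e,e\}}=0$. This proves the first assertion.

Under these identifications,
$$(\partial\phi)_e=\phi(x,z+\tau_e;z)+\phi(x,z;z+\tau_e).$$
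The sign is a plus because the two orderings of the points differ by a transposition. By (2.4), $\kappa\phi$ is the reduced cycle with components $\partial\phi$.

We claim that $H^0(\mathcal T\otimes\mathcal D)\to H^0(\operatorname{im}(\partial)\otimes\mathcal D)$ is surjective. Since $\partial$ is equivariant for translations, $\nu^*\partial$ is the pullback of $\partial|_{\mathbb P}$ by the second projection. By (3.1), the Künneth formula and (b), the claim holds after pulling back by $\nu$. Taking Galois invariants proves it. By (a), every reduced cycle is therefore a boundary.

Finally, the components indexed by $\{0\}$, $\{0,0\}$ and $\{0,0,0\}$ form the Koszul complex of $(C,M)$. An elliptic normal curve of degree $d$ satisfies $N_{d-3}$ [G, Theorem 4.a.1], so $K_{n-2,2}(C,M)=0$. Hence every cycle is homologous to a reduced one, and (2.3) is exact at $q=0$. ∎

## 4. Proof of Theorem A(1)

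Let $h=1$, and let $\tau=\tau_1$ have order greater than $n$. Every $\Gamma_D$ is then a disjoint union of paths. By Lemma 3.2, $\partial$ is surjective. So condition (a) holds, and we have an exact sequence
$$0\to\mathcal G\to\mathcal T_0\to\mathcal B|_{\mathbb P}\to0 .$$
By Lemma 3.1, $\mathcal G$ is a vector bundle of rank $n-1$ with $\det\mathcal G=\mathcal O(-3n)$, and
$$H^k(\mathcal G(-k))=0\qquad(0\le k\le n-2).$$
By Serre duality on $\mathbb P^{n-1}$, this says that $H^i(\mathcal G^\vee(-1-i))=0$ for all $i\ge1$. In other words, $\mathcal G^\vee$ is $(-1)$-regular.

In characteristic zero, the $j$-th exterior power of an $r$-regular bundle on projective space is $jr$-regular [L, 1.8.9–1.8.10]. Therefore
$$\mathcal G\cong(\Lambda^{n-2}\mathcal G^\vee)(-3n)$$
is $(2n+2)$-regular. In particular $H^1(\mathcal G(d-n))=0$ when $d-n\ge2n+1$. Proposition 3.3 now gives, for a general $(A,L)$,
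$$K_{n-2,2}(A,L)=0\qquad\text{if } d\ge3n+1 .$$
For $d\ge3p+7$, apply this with each of $2,\dots,p+2$ in place of $n$. We obtain $K_{i,2}(A,L)=0$ for all $i\le p$.

The groups with $k\ge3$ vanish for a standard reason. A general $L$ is globally generated [DHS, Proposition 2]. Let $W$ be the kernel of $H^0(L)\otimes\mathcal O_A\to L$. It has rank $d-1$ and determinant $L^{-1}$. Positive powers of $L$ have no higher cohomology, so the exterior powers of the evaluation sequence and Serre duality give
$$K_{i,k}(A,L)\cong H^1(\Lambda^{i+1}W\otimes L^{k-1})\cong H^2(\Lambda^{i+2}W\otimes L^{k-2})\cong H^0(\Lambda^{d-3-i}W\otimes L^{3-k})^\vee$$
for $k\ge3$. For $j\ge1$, the bundle $\Lambda^jW$ embeds in a direct sum of copies of $W$, and $H^0(W)=0$. So these groups vanish for $i<d-3$, and in particular for $i\le p$. ∎

## 5. Proof of Theorem A(2)

### 5.1. An obstruction to $N_p$

Let $(A,L)$ be a polarized abelian surface. Let $\mathcal I$ be the ideal sheaf of the reduced union of the diagonals $x_i=x_j$ in $A^n$. Every $\sigma\in\Lambda^nH^0(L)$ is a section of $\mathcal I\otimes L^{\boxtimes n}$.

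**Lemma 5.1.** *Suppose that $K_{n-2,2}(A,L)=0$. Then $\sigma\eta=0$ in $H^j(A^n,\mathcal I\otimes L^{\boxtimes n})$, for all $\sigma\in\Lambda^nH^0(L)$ and all $\eta\in H^j(A^n,\mathcal O)$ with $j>0$.*

*Proof.* For $k=1,2,3$, push $L^{\boxtimes(n-k)}\boxtimes L^k$ forward by the finite map
$$A^{n-k}\times A\to A_{n-1}\times A,\qquad(x_1,\dots,x_{n-k},y)\mapsto\Big(\sum[x_i]+(k-1)[y],\ y\Big).$$
Let $\mathcal C^k$ be the summand that is alternating in the $x_i$, with $\mathcal C^3=0$ if $n=2$. Setting $x_{n-k}=y$ defines a complex $\mathcal C^1\to\mathcal C^2\to\mathcal C^3$. Its complex of global sections is the Koszul complex computing $K_{n-2,2}(A,L)$.

Let $\mathcal Z=\ker(\mathcal C^1\to\mathcal C^2)$. Since $H^1(\mathcal C^1)=0$, we have
$$H^1(\mathcal Z)=\operatorname{coker}\big(H^0(\mathcal C^1)\to H^0(\mathcal C^1/\mathcal Z)\big)\subseteq K_{n-2,2}(A,L)=0 .$$
Now $\sigma$ is a section of $\mathcal Z$, and $\mathcal Z$ is contained in the direct image of $\mathcal I\otimes L^{\boxtimes n}$. It follows that $\sigma\cdot\mathrm{pr}_n^*\xi=0$ in $H^1(\mathcal I\otimes L^{\boxtimes n})$ for every $\xi\in H^1(A,\mathcal O)$. By symmetry the same holds for every $\mathrm{pr}_i^*\xi$. These classes generate the algebra $H^*(A^n,\mathcal O)$. ∎

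Let $\mathcal N\subset L_{(n)}$ be the sheaf on $A_n$ of symmetric sections of $\mathcal I\otimes L^{\boxtimes n}$. If $\eta$ is alternating under $\mathfrak S_n$, then $\sigma\eta$ lies in
$$H^j(A_n,\mathcal N)=H^j(A^n,\mathcal I\otimes L^{\boxtimes n})^{\mathfrak S_n}.$$

**Proposition 5.2.** *Let $2\le n\le d\le3n$. There exist a surface $(A,L)$ of type $(1,d)$, a section $\sigma\in\Lambda^nH^0(L)$ and an alternating class $\eta\in H^{n-1}(A^n,\mathcal O)$ such that*
$$H^{n-2}(A_n,\mathcal N)=0\qquad\text{and}\qquad\sigma\eta\ne0\ \text{ in }H^{n-1}(A_n,\mathcal N).$$

We will use the following openness statement twice.

**Lemma 5.3.** *Let $Y\to T$ be projective, let $\mathcal F$ be a coherent sheaf on $Y$ that is flat over $T$, and let $c\in H^j(Y,\mathcal F)$. The set of $t\in T$ with $H^{j-1}(\mathcal F_t)=0$ and $c_t\ne0$ is open.*

*Proof.* Near such a point $t_0$, the cohomology of $\mathcal F$ is computed, compatibly with base change, by a complex $P^\bullet$ of finite free modules whose differentials vanish at $t_0$. The hypothesis gives $P^{j-1}=0$. So for $t$ near $t_0$ we have $H^{j-1}(\mathcal F_t)=0$ and $H^j(\mathcal F_t)\subset P^j\otimes\mathbb C(t)$. The class $c$ is a section of $P^j$ that does not vanish at $t_0$. ∎

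*Proof of Theorem A(2), assuming Proposition 5.2.* Let $\mathcal X\to T$ be an irreducible family containing all surfaces of type $(1,d)$. A smooth morphism is analytically locally a product. Hence the union of the relative diagonals is flat over $T$ with reduced fibres, and the sheaves $\mathcal N$ form a flat family. The classes $\sigma$ and $\eta$ extend locally on $T$, because $h^0(L)$ and the $h^j(\mathcal O)$ are constant.

By Lemma 5.3, $\sigma\eta\ne0$ on the general member. By Lemma 5.1, $K_{n-2,2}\ne0$ for the general member, and hence for every member. This is the precise assertion of the theorem.

If $2\le d\le3p+6$, apply that assertion with $\min(p,d-2)$ in place of $p$ to see that $N_p$ fails. For $d=1$, even $N_0$ fails. ∎

### 5.2. Proof of Proposition 5.2

In Section 2, take $h=1$ and let $u$ be a primitive root of unity of order $\ell=2n+2$. Let $\pi:C\to B=C/\langle\tau\rangle$ be the quotient map. For $q\ne0$, put $(A,L)=(A_q,L_q)$.

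The coordinate $z$ defines a homomorphism $\varpi:A\to B$. Its kernel is the elliptic curve $F=\mathbb C^*/q^{2\ell\mathbb Z}$, and $L\cdot F=\ell$. Let $\psi:A_n\to B_n$ and $\pi_n:C_n\to B_n$ be the induced maps of symmetric products, and put
$$\mathcal V_q=\psi_*\mathcal N .$$
We will find the flat limit of $\mathcal V_q$ on the fixed variety $B_n$. Hilbert polynomials on $B_n$ are taken with respect to $P_{(n)}$, where $P$ is a line bundle of degree one on $B$. Define the polynomial
$$\Phi(x)=\frac xn\binom{x-3n-1}{n-1}.$$

**Step 1.** *For $q\neq 0$, we have $H^i(A_n,\mathcal N)=H^i(B_n,\mathcal V_q)$ for all $i$, and $\mathcal V_q$ has Hilbert polynomial $k\mapsto\Phi(d+k\ell)$.*

Let $\mu:A^{[n]}\to A_n$ be the Hilbert–Chow morphism, with reduced exceptional divisor $\mathcal E$. In terms of tautological bundles, put
$$\widetilde{\mathcal N}=\mu^*L_{(n)}(-\mathcal E)\cong\det L^{[n]}\otimes\det\mathcal O^{[n]}.$$
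A function on $A_n$ vanishes on the diagonal locus if and only if its pullback vanishes on $\mathcal E$. Hence $\mu_*\widetilde{\mathcal N}=\mathcal N$.

We claim that $\widetilde{\mathcal N}$ is nef over $B_n$. Let $\Gamma\subset A^{[n]}$ be an integral curve lying over a point $D\in B_n$. Regard $D$ as a subscheme of $B$. Every subscheme $Z$ parametrized by $\Gamma$ lies in
$$Y=\varpi^{-1}(D)\cong D\times F.$$
Write $L|_Y=L_1\otimes L_2$, where $L_1$ is pulled back from a line bundle of degree $n+1$ on $F$. Both $L_i$ then have degree $n+1$ on each reduced component of $Y$.

Filter $I_Z\subset\mathcal O_Y$ by its intersections with the powers of the nilradical. On each component, the quotients are ideal sheaves on $F$ of colength at most $n$. So $H^1(Y,I_Z\otimes L_i)=0$, and the tautological bundles $L_i^{[n]}$ on $\Gamma$ are globally generated. We have $\det L_i^{[n]}=\operatorname{Nm}(L_i)\otimes\det\mathcal O^{[n]}$, and the norm is multiplicative. Therefore
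$$\widetilde{\mathcal N}|_\Gamma\cong\det L_1^{[n]}\otimes\det L_2^{[n]},$$
which has nonnegative degree. This proves the claim.

The bundle $\widetilde{\mathcal N}$ is also ample on the general fibre $F^n$ of $\psi\mu$. So it is nef and big both over $B_n$ and over $A_n$. The canonical bundle of $A^{[n]}$ is trivial. By relative Kawamata–Viehweg vanishing, the higher direct images of $\widetilde{\mathcal N}$ under both $\mu$ and $\psi\mu$ vanish. This gives the equality of cohomology groups.

For every line bundle $L'$ on an abelian surface, [EGL, Theorem 5.3] states that
$$\chi\big(A^{[n]},\mu^*L'_{(n)}(-\mathcal E)\big)=\Phi(\chi(L')).$$
Apply this to $L'=L\otimes\varpi^*P^k$, for which $\chi(L')=d+k\ell$. This gives the Hilbert polynomial.

**Step 2.** *The limit of $\mathcal V_q$ as $q\to0$.*

Formula (2.2), applied to local sections, gives an isomorphism of $\mathcal O_B$-modules $\Theta:\pi_*M\to\varpi_*L$. Its inverse takes the coefficient of $w^0$. (By GAGA, we need not distinguish analytic from algebraic sheaves.) Taking external products and invariants, we identify $\psi_*L_{(n)}$ with the fixed sheaf
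$$\mathcal S=\pi_{n*}M_{(n)}.$$

A symmetric local section $f(z_1,\dots,z_n)$ of $\mathcal S$ lies in $\mathcal V_q$ exactly when $\Theta^{\boxtimes n}f$ vanishes on the diagonal $(z_1,w_1)=(z_2,w_2)=(z,w)$. The restriction to this diagonal is a section of $L^2\boxtimes L^{\boxtimes(n-2)}$. By the functional equations, it is determined by its coefficients of $w^0$ and $w^1$ that are constant in $w_3,\dots,w_n$. After dividing the second by $q$, these two coefficients are
$$r_q(f)=\Big(\sum_{m\in\mathbb Z}q^{2m^2}f(u^mz,u^{-m}z,z_3,\dots,z_n),\ \ \sum_{m\in\mathbb Z}q^{2m(m-1)}f(u^mz,u^{1-m}z,z_3,\dots,z_n)\Big).$$
Thus $\mathcal V_q$ is the kernel of an $\mathcal O_{B_n}$-linear map $r_q:\mathcal S\to\mathcal S'$. Here $\mathcal S'$ is the direct image of $(M_{\{0,0\}}\oplus M_{\{0,1\}})\boxtimes M^{\boxtimes(n-2)}$ under
$$C^{n-1}\to B_n,\qquad (z,z_3,\dots,z_n)\mapsto2[\pi z]+[\pi z_3]+\dots+[\pi z_n].$$

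The map $q\mapsto r_q$ takes values in the finite-dimensional space $\operatorname{Hom}(\mathcal S,\mathcal S')$. It extends holomorphically to $q=0$, with
$$r_0(f)=\big(f(z,z,z_3,\dots,z_n),\ 2f(z,uz,z_3,\dots,z_n)\big).$$
Let $\Delta_\tau\subset C_n$ be the prime divisor that is the image of $\beta_1$. Then
$$\mathcal V_0:=\ker r_0=\pi_{n*}\mathcal N_0,\qquad\mathcal N_0=M_{(n)}(-\Delta_0-\Delta_\tau)=\mathcal D\otimes\mathcal A(-\Delta_\tau).$$

Since $2\tau\ne0$, the map $\beta_1$ is birational onto $\Delta_\tau$. So $\Delta_\tau$ has degree $2n$ on $\mathbb P$, by Lemma 3.1. It is also invariant under translations. By (3.1),
$$\nu^*\mathcal N_0\cong M'\boxtimes\mathcal O(d-4n),\qquad\deg M'=nd.\tag{5.1}$$
As $\nu$ is étale of degree $n^2$, we get $\chi(\mathcal N_0)=\Phi(d)$. Twisting by $P_{(n)}^k$ replaces $M$ by a line bundle of degree $d+k\ell$. So *$\mathcal V_0$ has the same Hilbert polynomial as $\mathcal V_q$ for $q\neq 0$.*

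Since $d\le3n$, the bundle $\mathcal O(d-4n)$ on $\mathbb P^{n-1}$ has cohomology only in degree $n-1$. So (5.1) also gives
$$H^{n-2}(B_n,\mathcal V_0)=0.\tag{5.2}$$

**Step 3.** *The product is nonzero in the limit.*

Let $\mathcal A_B$ be the sheaf of alternating functions on $B_n$. The pullback to $C^n$ of such a function vanishes where $z_2=z_1+\tau$. So pullback gives maps
$$H^{n-1}(B_n,\mathcal A_B)\to H^{n-1}(C_n,\mathcal A(-\Delta_\tau))\to H^{n-1}(C_n,\mathcal A).$$
The composite is bijective, because the isogeny $C^n\to B^n$ induces an equivariant isomorphism on $H^*(\mathcal O)$.

Since $\mathcal A\cong\omega_{C_n/C}$, the last group is one-dimensional and restricts isomorphically to $H^{n-1}(\mathbb P,\mathcal O(-n))$, for every fibre $\mathbb P$. Let $\eta_B$ generate $H^{n-1}(B_n,\mathcal A_B)$. It follows that its image
$$\eta'\in H^{n-1}\big(\mathbb P,\mathcal A(-\Delta_\tau)|_{\mathbb P}\big)=H^{n-1}(\mathbb P,\mathcal O(-3n))$$
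is nonzero.

By Serre duality, $\eta'$ is a nonzero linear functional on the forms of degree $2n$. Our hypothesis on $d$ says exactly that
$$0\le d-n\le 2n .$$
So every monomial of degree $2n$ is divisible by one of degree $d-n$. Hence there is a form $s$ of degree $d-n$ with $s\eta'\ne0$.

If $d>n$, then $\nu^*(\mathcal D(-\mathbb P))$ is the external product of $\mathcal O(d-n)$ and a line bundle of degree $nd-n^2>0$. So $H^1(\mathcal D(-\mathbb P))=0$, and $s$ extends to a section $\sigma_C\in H^0(\mathcal D)=\Lambda^nV$. If $d=n$, let $\sigma_C$ generate $\Lambda^nV$, and choose the fibre $\mathbb P$ so that $\sigma_C|_{\mathbb P}\ne0$.

In both cases, multiplication by $\sigma_C$ defines a map
$$j:\mathcal A_B\to\mathcal V_0\subset\mathcal S\qquad\text{with}\qquad j(\eta_B)\ne0\ \text{ in }H^{n-1}(B_n,\mathcal V_0).\tag{5.3}$$
Indeed, $H^{n-1}(B_n,\mathcal V_0)=H^{n-1}(C_n,\mathcal N_0)$, and this class restricts on $\mathbb P$ to $\sigma_C|_{\mathbb P}\cdot\eta'\ne0$.

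**Step 4.** *Passing to $q\neq0$.*

For $q\ne0$, put $\sigma=\Theta^{\boxtimes n}\sigma_C\in\Lambda^nH^0(L)$. Since $\Theta$ is $\mathcal O_B$-linear, the map $j:\mathcal A_B\to\mathcal S=\psi_*L_{(n)}$ multiplies the pullback of an alternating function by $\sigma$. Such a product vanishes on the diagonals, so $r_q\circ j=0$. Under the identification of Step 1, the class $j(\eta_B)\in H^{n-1}(\mathcal V_q)$ is $\sigma\eta$, where $\eta$ is the pullback of $\eta_B$ to $A^n$.

Consider the vector space $\{r\in\operatorname{Hom}(\mathcal S,\mathcal S'):r\circ j=0\}$ and the cokernel of the universal map over it. Let $T$ be the flattening stratum of this cokernel that has the Hilbert polynomial of $\operatorname{coker}r_0$. By Steps 1 and 2, $T$ contains $r_q$ for all $|q|<1$.

Over $T$ the cokernel is flat. So the image and the kernel are flat too, and the kernel commutes with base change. The class $j(\eta_B)$ is defined on the whole family of kernels. By (5.2), (5.3) and Lemma 5.3, for small $q\ne0$ we have
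$$H^{n-2}(\mathcal V_q)=0\qquad\text{and}\qquad j(\eta_B)\ne0\ \text{ in } H^{n-1}(\mathcal V_q).$$
By Step 1, this proves Proposition 5.2, and with it Theorem A. ∎

## 6. Proof of Theorem B

Let $d\ge3\cdot2^g-2$. By [I2, Theorem 1.3], a general $(A,L)$ of type $(1,\dots,1,d)$ with $d\ge2^{g+1}-1$ is projectively normal, and its ideal is generated by quadrics and cubics. So it suffices to prove that $K_{1,2}(A,L)=0$.

We apply Proposition 3.3 with $n=3$, choosing the $u_i$ so that $m\mapsto\tau_m$ is injective.

*Condition (a).* Each $\Gamma_D$ is a simple graph on at most three vertices. By Lemma 3.2, we need only consider triangles. The vertices of a triangle can be ordered as
$$z_0,\qquad z_1=z_0+\tau_e,\qquad z_2=z_1+\tau_{e'},\qquad\text{with }e,\ e',\ e+e'\in E.$$
The displacements $t_0,t_1,t_2$ of these three points, measured in a flat coordinate on $C$, are local coordinates on $C_3$. In these coordinates $\partial$ is the map
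$$\mathcal O^3\to\bigoplus_{i<j}\mathcal O/(t_i-t_j),\qquad(f_0,f_1,f_2)\mapsto(f_i-f_j)_{i<j}.$$

For a reduced cycle $s$, the equation $(\kappa s)_{\{0,e,e+e'\}}=0$ reads
$$s_{e'}(z_0;z_1)+s_{e+e'}(z_1;z_0)+s_e(z_2;z_0)=0,$$
and it holds on all translates of the triangle. Trivialize $\mathcal D$ locally using the ordering $(z_0,z_1,z_2)$, and let $s_{ij}\in\mathcal O/(t_i-t_j)$ be the components of $s$. The three terms above correspond to the orderings $(z_0,z_2,z_1)$, $(z_1,z_2,z_0)$ and $(z_2,z_1,z_0)$, whose signs are $-,+,-$. So the equation says that
$$s_{02}\equiv s_{01}+s_{12}\pmod{(t_0-t_1,\ t_1-t_2)}.$$
We can therefore choose lifts $\tilde s_{ij}\in\mathcal O$ with $\tilde s_{02}=\tilde s_{01}+\tilde s_{12}$. Then $s=\partial(\tilde s_{02},\tilde s_{12},0)$ locally, as required.

*Condition (b).* Here $\mathbb P=\mathbb P^2$. Let $\mathcal J\subset\mathcal B|_{\mathbb P}$ be the image of $\mathcal T_0$. It has finite colength, because $\mathbb P$ contains only finitely many triangles. It has no nonzero subsheaf of finite length, so it has projective dimension at most one. Hence $\mathcal G$ is a vector bundle of rank two. By Lemma 3.1 its degree is $-c$, where
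$$c=3+6(2^{g-1}-1)=3(2^g-1).$$
For $k>0$, Lemma 3.1 gives $H^0(\mathcal J(-k))=0$ and $H^1(\mathcal T_0(-k))=0$. Hence $H^1(\mathcal G(-k))=0$. Since $\mathcal G^\vee\cong\mathcal G(c)$ and $d>c$, Serre duality gives
$$H^1(\mathcal G(d-3))^\vee\cong H^1(\mathcal G(c-d))=0 .$$
This proves the first assertion.

For the converse, suppose that $N_1$ holds, and let $I$ be the homogeneous ideal of $A$. Surjectivity of $\operatorname{Sym}^2H^0(L)\to H^0(L^2)$ gives $d\ge2^{g+1}-1$. Surjectivity of $H^0(L)\otimes I_2\to I_3$ gives
$$d\left(\binom{d+1}2-2^gd\right)\ge\binom{d+2}3-3^gd,$$
that is, $d\,(3\cdot2^g-d)\le3^{g+1}-1$. The two inequalities together give the stated bound. ∎
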